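\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbf Q}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\J{\mathcal J}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\Spec{\operatorname{Spec}}

\title[THE SEMPLE-NASH MODIFICATION IN ARBITRARY CHARACTERISTIC]{THE SEMPLE-NASH MODIFICATION AND LOCAL UNIFORMIZATION IN ARBITRARY CHARACTERISTIC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study iterated Semple-Nash modifications of an arbitrary variety over a perfect field, normalizing at each step if the characteristic is positive. In the first part we bound their total ramification, independently of the number of steps, by a power of the jacobian ideal of the variety. In the second part we deduce that they uniformize all valuations of maximal rank, all discrete valuations, those coming from the completed algebraic closure of a discretely valued field, and the Abhyankar valuations with generic weights. Thus in every characteristic a variety has a functorial smooth birational model, locally of finite type, which satisfies the valuative criterion of properness for discrete valuation rings.
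\end{abstract}

\section*{Introduction}

The first part of this paper concerns the sequence
\[ X=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots \]
of Semple-Nash modifications of a variety of dimension $d$ over a perfect field. Each modification is followed by a normalization, which may be omitted in characteristic zero. We attach an effective divisor to each step and prove two facts. A sequence of points which remains singular must lie on infinitely many of these divisors, and the sum of the divisors is bounded in terms of the jacobian ideal of $X$. The bound holds because the formal flows of $X$ lift to all the $X_n$.

In the second part we apply this to valuations. The center on $X_n$ is non-singular for large $n$ for every valuation whose value group is $\Z^r$ with the lexicographic order. The same holds for valuations given by power series with rational exponents tending to infinity, and for Abhyankar valuations whose weights avoid a meager set independent of $X$. The general statement is Theorem \ref{main}. For arcs the number of steps is uniformly bounded in terms of the order of the jacobian ideal (Corollary \ref{arcs}). It follows that the union of the non-singular loci of the $X_n$ is a functorial resolution of singularities of $X$, except that it need not be quasi-compact (Theorem \ref{model}).

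These results bear on the question of Semple \cite{S} and Nash, whether $X_n$ is non-singular for large $n$. In characteristic zero, Nobile \cite{No} showed that the modification of a singular variety is never an isomorphism, Hironaka \cite{H} treated divisorial valuations, and Spivakovsky \cite{Sp} resolved surfaces by the normalized sequence. Gonz\'alez P\'erez and Teissier \cite{GT} uniformized the monomial valuations of maximal rank on toric varieties by blowing up logarithmic jacobian ideals, which in characteristic zero is the Semple-Nash modification. Their paper is our starting point: in characteristic zero our theorem removes from theirs the assumptions that the variety is toric and the valuation monomial. In positive characteristic, Duarte and N\'u\~nez-Betancourt \cite{DN} extended Nobile's theorem to normal varieties, and normal toric surfaces are resolved in \cite{DJN}. We know of no published extension to positive characteristic even of Hironaka's theorem. Local uniformization by non-canonical models, for Abhyankar valuations and for certain subfields of their completions, is due to Knaf and Kuhlmann \cite{KK1}, \cite{KK2}.

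We do not prove resolution of singularities, nor local uniformization of all valuations. Neither can be obtained from this process: Castillo, Duarte, Leyton-\'Alvarez and Liendo \cite{CDLL} found, in every characteristic and every dimension at least four, varieties for which it never ends. See also \cite{CDLL2} for dimension three without normalization. The questions which remain are stated at the end of the paper.

\medskip
\centerline{\textbf{Part I: The ramification of the Semple-Nash sequence}}
\medskip

Throughout, $k$ is a perfect field of characteristic $p\geq0$. A variety is an integral separated $k$-scheme of finite type. We denote by $X$ a variety of dimension $d\geq 1$, by $K$ its function field, and by $z=(z_1,\dots,z_d)$ a set of indeterminates. Differentials are taken over $k$. Our references for commutative algebra are \cite{B} and \cite{M}.

\section{The Semple-Nash sequence: preliminaries}

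For $f=(f_1,\dots,f_d)\in K^d$ we write $df=df_1\wedge\dots\wedge df_d$, an element of the one-dimensional $K$-vector space $\Omega^d_K$. If $A$ is a $k$-subalgebra of $K$, let $N(A)\subset\Omega^d_K$ be the $A$-module generated by the $df$ with $f\in A^d$. These modules define a coherent sheaf $N_X$, the quotient of $\Lambda^d\Omega^1_X$ by its torsion.

The \emph{Semple-Nash modification} of $X$ is the closure of the graph of the Gauss map. By the Pl\"ucker embedding it is the blowing-up of the fractional ideal $N_X$. Over an affine open set $\Spec A$ it is therefore covered by the spectra of the rings $A[N(A)/df]$, for $f\in A^d$ with $df\neq0$.

\begin{definition}
The \emph{Semple-Nash sequence} of $X$ is defined by $X_0=X$, and by taking for $X_{n+1}$ the normalization of the Semple-Nash modification of $X_n$. If $p=0$ we give the same name to the sequence obtained without any normalization, and every statement below applies to both sequences.
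\end{definition}

The map $X_{n+1}\to X_n$ is proper, and is an isomorphism over the non-singular locus. Normalization cannot be omitted if $p>0$, since a singular curve may then be equal to its Semple-Nash modification \cite{No}.

\begin{definition}
A \emph{thread} is a sequence of points $\xi_n\in X_n$, not necessarily closed, such that $\xi_{n+1}$ maps to $\xi_n$. We set $R_n=\mathcal O_{X_n,\xi_n}$ and $R_\infty=\bigcup_nR_n\subset K$. The thread is \emph{regular} if some $R_n$ is regular, in which case $R_n=R_{n+1}=\dots=R_\infty$.
\end{definition}

The ring $R_\infty$ is local and dominates each $R_n$. It need not be noetherian.

\begin{notation}\label{omega}
Given a thread, the module $N(R_n)R_{n+1}$ is free of rank one. We choose a generator of the form $\omega_n=dx^{(n)}$ with $x^{(n)}\in R_n^d$. Then $R_{n+1}$ is a localization of $R_n[N(R_n)/\omega_n]$ or of its normalization. Since $N(R_n)\subset N(R_{n+1})$, we have
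\[ e_n:=\omega_n/\omega_{n+1}\in R_{n+2}. \]
This is a local equation of the effective Cartier divisor $E_n$ on $X_{n+2}$ defined by the inclusion of invertible sheaves $N_{X_n}\mathcal O_{X_{n+2}}\subset N_{X_{n+1}}\mathcal O_{X_{n+2}}$. We call $E_n$ the $n$-th \emph{ramification divisor}, and use the same symbol for its pull-backs.
\end{notation}

\section{Local rings which are stable under Taylor expansion}

Let $x\in K^d$ be such that $dx\neq0$. The extension $K/k(x)$ is finite and separable, so there is a unique homomorphism of $k$-algebras
\[ \tau=\tau_x\colon K\to K[[z]],\qquad \tau(f)=\sum_\alpha D_\alpha(f)z^\alpha, \]
with $\tau(x_i)=x_i+z_i$ and $D_0(f)=f$. The coefficient of $z_i$ is the derivation $\partial_i=\partial/\partial x_i$.

Deducing regularity from stability under the $\partial_i$ is the idea of Teissier's proof of Nobile's theorem \cite{T}, and its use along a valuation goes back to \cite{H}. We need a version without any finiteness assumption.

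\begin{proposition}\label{taylor}
Let $A$ be a local ring with field of fractions $K$, such that $k[x]\subset A$ and $\tau(A)\subset A[[z]]$. Then $A$ is a local ring of an \'etale $k[x]$-algebra.
\end{proposition}

\noindent\textit{Proof.} Put $P=k[x]$ and let $\kappa$ be the residue field of $A$. Reducing the coefficients of $\tau$ gives a local homomorphism $\psi\colon A\to\kappa[[z]]$. On $P$ it is the composite of $P\to\kappa[x]$ with the completion at a rational point. Hence $P\to\kappa[[z]]$ is injective, and it is a regular homomorphism because $k$ is perfect and $\kappa[x]$ is excellent. Every non-zero ideal of $A$ contains a non-zero element of $P$, since $K$ is algebraic over $k(x)$. So $\psi$ is injective, and we extend it to the fields of fractions.

We first construct an \'etale local ring containing $A$. Let $B$ be the integral closure of $P$ in $K$. It is finite over $P$, and $\psi(B)\subset\kappa[[z]]$. Put $\n=B\cap\psi^{-1}((z))$ and $T=B_\n$. The ring $B\otimes_P\kappa[[z]]$ is normal, because normality ascends along regular homomorphisms (\cite{M}, \S 32). It is also finite and torsion free over $\kappa[[z]]$, because $B$ embeds in a free $P$-module. It is thus a product of domains, each a finite extension of $\kappa[[z]]$.

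The retraction $B\otimes_P\kappa[[z]]\to\kappa[[z]]$ given by $\psi$ factors through one of these domains. Its kernel there is a prime ideal lying over zero, hence is zero, and this factor equals $\kappa[[z]]$. It follows that the local homomorphism $T\to\kappa[[z]]$ is faithfully flat and that $\Omega^1_{T/P}\otimes_T\kappa[[z]]=0$. So $T$ is flat and unramified over $P$, that is, $B$ is \'etale over $P$ at $\n$. If $f,g\in T$ and $\psi(f/g)\in\kappa[[z]]$, then $f\in gT$ by faithful flatness. In particular $A\subset T$.

We show next that every valuation ring $V$ of $K$ dominating $A$ contains $T$. Let $0=\p_0\subset\dots\subset\p_r$ be the prime ideals of $V$. Take $b\in B$ and write $b=f/g$ with $f,g\in A$, so that
\begin{equation}\label{quot}
\tau(g)\tau(b)=\tau(f).
\end{equation}
Since $\psi(g)\ne0$, some coefficient of $\tau(g)$ is a unit of $V$. We prove by induction on $i$ that $\tau(b)\in V_{\p_i}[[z]]$, the case $i=0$ being clear. Assume this for $i-1$, reduce the coefficients modulo $\p_{i-1}$, and let $W=V_{\p_i}/\p_{i-1}$. By (\ref{quot}) the reduction of $\tau(b)$ lies in the field of fractions of $W[[z]]$. It is integral over $W[[z]]$, since $b$ is integral over $P$. Now $W$ is a valuation ring of rank one, hence completely integrally closed, and then so is $W[[z]]$ (\cite{B}, Ch.~VI, \S4, no.~5 and Ch.~V, \S1, no.~4). The reduction of $\tau(b)$ therefore lies in $W[[z]]$, which completes the induction.

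Thus $\tau(b)\in V[[z]]$, and by (\ref{quot}) its reduction modulo $\p_r$ is $\psi(b)$. The constant terms show that $B\subset V$ and $B\cap\p_r=\n$. Hence $T\subset V$.

The integral closure of $A$ in $K$ is the intersection of the valuation rings dominating $A$, so $T$ is integral over $A$. For $s\in B\setminus\n$ the element $1/s$ is then integral over $A[B]$, and hence belongs to $A[B]$. This shows that $T=A[B]$ is a finite $A$-module, so the conductor $\mathfrak c=\{c\in A\mid cT\subset A\}$ is not zero. We have $\tau(T)\subset T[[z]]$ because $T$ is formally \'etale over $P$. For $c\in\mathfrak c$ and $t\in T$, the formula
\[ D_\alpha(c)\,t=D_\alpha(ct)-\sum_{\beta\leq\alpha,\ \beta\neq\alpha}D_\beta(c)D_{\alpha-\beta}(t) \]
shows by induction on $|\alpha|$ that $D_\alpha(c)\in\mathfrak c$. If $c\neq0$, one of the $D_\alpha(c)$ is a unit of $A$ because $\psi(c)\ne0$. Therefore $A=T$. \hfill$\Box$

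\medskip
In positive characteristic the first derivatives suffice if the ring is normal. The argument is adapted from \cite{DN}, where the ring is noetherian.

\begin{lemma}\label{first}
Let $A$ be a subring of $K$ containing $k[x]$ and stable under $\partial_1,\dots,\partial_d$. If $p>0$, assume that $A$ is integrally closed in $K$. Then $\tau(A)\subset A[[z]]$.
\end{lemma}

\noindent\textit{Proof.} If $p=0$ we have $D_\alpha=\partial^\alpha/\alpha!$. If $p>0$, then $x$ is a $p$-basis of $K$, so any $f\in A$ can be written as $\sum f_\alpha^px^\alpha$ with $f_\alpha\in K$ and $0\leq\alpha_i<p$. Choose $\alpha$ with $f_\alpha\neq0$ and $|\alpha|$ maximal. Then $\alpha!f_\alpha^p=\partial^\alpha f\in A$, so $f_\alpha\in A$ by integral closedness. Subtracting this term and repeating, we find that all the $f_\alpha$ are in $A$.

By iteration, for every power $q$ of $p$ each element of $A$ is a sum of terms $a^qx^\alpha$ with $a\in A$. We have $\tau(a^qx^\alpha)\equiv a^q(x+z)^\alpha$ modulo $(z_1^q,\dots,z_d^q)$, and $q$ is arbitrarily large. \hfill$\Box$

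\begin{theorem}\label{criterion}
A thread is regular if and only if $e_n$ is a unit of $R_\infty$ for all large $n$.
\end{theorem}

\noindent\textit{Proof.} If $R_m$ is regular, all the $\omega_n$ with $n\geq m$ generate $N(R_m)$, and their quotients are units.

Conversely, suppose that $e_n$ is a unit for $n\geq m$, and put $x=x^{(m)}$. For $n\geq m$ we have $N(R_n)\subset R_\infty\omega_n=R_\infty dx$. If $f\in R_n$, the form obtained from $dx$ by replacing $dx_i$ with $df$ belongs to $N(R_n)$ and equals $\partial_i(f)\,dx$. So $R_\infty$ is stable under the $\partial_i$. If $p>0$ it is integrally closed, as an increasing union of normal rings. By Lemma \ref{first} and Proposition \ref{taylor}, the ring $R_\infty$ is regular and is a localization of a finitely generated subalgebra. This subalgebra lies in some $R_n$. Since $R_\infty$ dominates $R_n$, the two rings are equal. \hfill$\Box$

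\section{Formal flows}

\begin{definition}
A \emph{formal flow} is a homomorphism of $k$-algebras $\varphi\colon K\to K[[z]]$ with $\varphi(f)\equiv f$ modulo $(z)$ for all $f$. It \emph{preserves} a subring $A$ of $K$ if $\varphi(A)\subset A[[z]]$.
\end{definition}

These are the Hasse-Schmidt derivations in $d$ variables. The next lemma is the formal version of the familiar fact that automorphisms lift to the Semple-Nash modification. The part concerning normalization is due to Seidenberg \cite{Se}.

\begin{lemma}\label{lift}
Given a thread, a formal flow which preserves $R_0$ preserves every $R_n$.
\end{lemma}

\noindent\textit{Proof.} Suppose that $\varphi$ preserves a ring $A$, essentially of finite type over $k$ and with field of fractions $K$. By Notation \ref{omega} there are three operations to consider.

The flow preserves any localization of $A$, because $\varphi(s)$ has constant term $s$.

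It preserves the normalization $\bar A$. Indeed, if $a\in\bar A$, then $\varphi(a)$ is integral over $A[[z]]$ and lies in its field of fractions, and $\bar A[[z]]$ is normal because $\bar A$ is noetherian and normal.

Finally, let $A'=A[N(A)/\omega]$ with $0\ne\omega\in N(A)$. Differentiation of the coefficients is a derivation $d\colon K[[z]]\to\Omega^1_K[[z]]$. The derivation $d\circ\varphi$ induces, on $d$-th exterior powers, a $\varphi$-semilinear map
\[ \varphi\colon\Omega^d_K\to\Omega^d_K[[z]],\qquad a\,df\mapsto\varphi(a)\,d\varphi(f_1)\wedge\dots\wedge d\varphi(f_d). \]
This map is the identity modulo $(z)$ and sends $N(A)$ into $N(A)[[z]]$. So $\varphi(\eta)/\omega\in A'[[z]]$ for all $\eta\in N(A)$. The series $\varphi(\omega)/\omega$ has constant term $1$ and is a unit of $A'[[z]]$. Hence
\[ \varphi(\eta/\omega)=(\varphi(\eta)/\omega)\,(\varphi(\omega)/\omega)^{-1}\in A'[[z]], \]
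and $\varphi$ preserves $A'$. \hfill$\Box$

\begin{notation}\label{minor}
Let $\J$ be the jacobian ideal of $X$, that is, the $d$-th Fitting ideal of $\Omega^1_X$. Its zero set is the singular locus. Suppose that $X=\Spec A$ is closed in the affine space of dimension $d+c$. Split the coordinates as $x=(x_1,\dots,x_d)$ and $y=(y_1,\dots,y_c)$, and choose polynomials $F=(F_1,\dots,F_c)$ vanishing on $X$. Let $F_y$ be the matrix $(\partial F_i/\partial y_j)$, with entries viewed in $A$. We call $\Delta=\det F_y$ a \emph{jacobian minor}. These minors generate $\J$. If $\Delta\neq0$, then $dx\neq0$.
\end{notation}

There are enough flows preserving $X$. This is a form of Newton's lemma, as used for instance by Tougeron \cite{To}.

\begin{lemma}\label{newton}
If $\Delta\neq0$, the formal flow $\varphi(f)=\tau_x(f)(\Delta^2z)$ preserves $A$.
\end{lemma}

\noindent\textit{Proof.} Let $u=(u_1,\dots,u_c)$ be indeterminates. Expanding in $A[z,u]$ gives
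\[ F(x+\Delta^2z,\,y+\Delta u)=\Delta F_y\,u+\Delta^2G(z,u), \]
where the entries of $G$ lie in the ideal $(z)+(u)^2$. Let $H$ be the product of $-G$ by the adjugate matrix of $F_y$. Its entries lie in the same ideal, and
\begin{equation}\label{fix}
F(x+\Delta^2z,\,y+\Delta u)=\Delta F_y\cdot\bigl(u-H(z,u)\bigr).
\end{equation}
By successive approximations, the equation $u=H(z,u)$ has a solution $u(z)$ with entries in $(z)A[[z]]$. Both $y+\Delta u(z)$ and $\varphi(y)$ solve $F(x+\Delta^2z,Y)=0$ in $K[[z]]$, and both reduce to $y$ modulo $(z)$. They are equal because $F_y$ is invertible over $K$. Thus
\begin{equation}\label{flow}
\varphi(x)=x+\Delta^2z,\qquad\varphi(y)=y+\Delta u(z),
\end{equation}
and the lemma follows. \hfill$\Box$

\section{A bound for the ramification divisors}

\begin{theorem}\label{bound}
Suppose that $X$ is affine, and let $\Delta\ne0$ be a jacobian minor. For every $n\geq2$ we have, on $X_n$,
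\[ E_0+E_1+\dots+E_{n-2}\leq2d\operatorname{div}(\Delta). \]
\end{theorem}

\noindent\textit{Proof.} Every point of $X_n$ belongs to a thread. The flow of Lemma \ref{newton} preserves all the rings $R_j$ of this thread, by Lemma \ref{lift}. So do its linear coefficients, which are the derivations $\Delta^2\partial_i$. Consider the $K$-linear form $\theta$ on $\Omega^d_K$ with $\theta(dx)=\Delta^{2d}$. We have $\theta(df)=\det(\Delta^2\partial_if_j)$, hence $\theta(\omega_{n-1})\in R_{n-1}$. Writing $dx=a\omega_0$ with $a\in R_1$, we obtain
\[ \Delta^{2d}=\theta(dx)=a\,e_0e_1\cdots e_{n-2}\,\theta(\omega_{n-1}). \]
So $e_0\cdots e_{n-2}$ divides $\Delta^{2d}$ in $R_n$. \hfill$\Box$

\begin{corollary}
A thread is regular if and only if $R_\infty$ satisfies the ascending chain condition for principal ideals.
\end{corollary}

\noindent\textit{Proof.} A regular local ring satisfies the condition. For the converse, apply it to the ideals generated by the elements $\Delta^{2d}/(e_0\cdots e_n)$ of $R_\infty$, and use Theorem \ref{criterion}. \hfill$\Box$

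\medskip
Theorem \ref{criterion} also has a uniform version.

\begin{proposition}\label{uniform}
For every integer $l$ there is an $n\geq 2$ such that each singular point of $X_n$ lies on more than $l$ of the divisors $E_0,\dots,E_{n-2}$.
\end{proposition}

\noindent\textit{Proof.} Let $S_n$ be the set of singular points of $X_n$ lying on at most $l$ of these divisors. It is constructible, hence compact and Hausdorff for the constructible topology, and $S_{n+1}$ maps continuously to $S_n$. If no $S_n$ were empty, their projective limit would not be empty. An element of the limit is a thread which is not regular and for which at most $l$ of the $e_n$ are non-units. This contradicts Theorem \ref{criterion}. \hfill$\Box$

\medskip
\begin{center}
\textbf{Part II: Local uniformization on arbitrary varieties by Semple-Nash modifications}
\end{center}
\medskip

Along a valuation, Part I gives a series of non-negative terms, the values of the $e_n$. Its partial sums are bounded, and the center becomes non-singular as soon as only finitely many terms are non-zero. This settles the value group $\Z$. Higher ranks follow by induction, provided that we allow valuations of subvarieties of $X$. We then use the flows a second time, to show that nearby valued points have the same centers on all the $X_n$. This allows us to pass to completions. Finally a compactness argument in the space of orders, which was brought into this subject in \cite{GT}, gives the generic Abhyankar valuations.

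\section{Valued points and discrete valuations}

A \emph{valued field} will be an extension $L$ of $k$ with a valuation $\nu$ which is trivial on $k$. We denote its valuation ring by $V$ and the maximal ideal by $\m$.

\begin{definition}
A \emph{valued point} of $X$ with values in $L$ is a $k$-morphism $\gamma\colon\Spec V\to X$ which sends the generic point into the non-singular locus. By properness it has unique liftings $\gamma_n\colon\Spec V\to X_n$. The images of the closed point form a thread, and we say that $\gamma$ is \emph{uniformized} if this thread is regular. The valued field $L$ has \emph{property} (U) if every valued point of every variety, with values in $L$, is uniformized.
\end{definition}

We write also $\gamma$ for the local homomorphism $R_\infty\to V$ defined by the liftings. A valuation of $K$ having a center on $X$ is a valued point with $L=K$. Property (U) passes to valued subfields.

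If $V$ has finite rank, with prime ideals $0=\p_0\subset\dots\subset\p_r$, its \emph{constituents} are the valued fields of rank one whose valuation rings are the $V_{\p_i}/\p_{i-1}$. We call $L$ \emph{discrete} if it has finite rank and all its constituents have value group $\Z$. This means that its value group is $\Z^r$ with the lexicographic order.

\begin{lemma}\label{compose}
A valued field of finite rank has property {\rm(U)} if all its constituents have it.
\end{lemma}

\noindent\textit{Proof.} Let $\gamma$ be a valued point. We show by induction on $i$ that $\gamma_n(\p_i)$ is a non-singular point for large $n$. This holds for $i=0$ by definition. If $\gamma_m(\p_{i-1})$ is non-singular, the restriction of $\gamma_m$ to $\Spec(V_{\p_i}/\p_{i-1})$ is a valued point of $X_m$, so it is uniformized. The Semple-Nash sequence of $X_m$ is $(X_n)_{n\geq m}$, and the thread of this restriction is $(\gamma_n(\p_i))_{n\geq m}$. \hfill$\Box$

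\begin{theorem}\label{discrete}
A discrete valued field has property {\rm(U)}, and so does every valued field algebraic over it.
\end{theorem}

\noindent\textit{Proof.} For the first assertion we may assume by Lemma \ref{compose} that the value group is $\Z$. Let $\gamma$ be a valued point, and replace $X$ by an affine neighborhood of its center. There is a jacobian minor with $\gamma(\Delta)\neq0$. By Theorem \ref{bound},
\begin{equation}\label{sum}
\sum_{j\geq0}\nu(\gamma(e_j))\leq2d\,\nu(\gamma(\Delta)).
\end{equation}
The terms are non-negative integers, so almost all are zero. As $\gamma$ is local, almost all the $e_j$ are units of $R_\infty$, and Theorem \ref{criterion} applies.

A valued point with values in an algebraic extension takes its values in a finite extension, and a finite extension of a discrete valued field is discrete. \hfill$\Box$

\begin{corollary}\label{maxrank}
Every divisorial valuation of $K$, and every valuation of $K$ of rank $d$, having a center on $X$ has a non-singular center on $X_n$ for large $n$.
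\end{corollary}

\noindent\textit{Proof.} These valuations realize equality in Abhyankar's inequality, so their value groups are finitely generated. Their rank equals their rational rank, so they are discrete. \hfill$\Box$

\begin{corollary}\label{arcs}
For every integer $e$ there is an $n$, depending only on $X$ and $e$, with the following property. If $\gamma$ is a valued point with value group $\Z$ along which $\J$ has order at most $e$, then its center on $X_n$ is non-singular.
\end{corollary}

\noindent\textit{Proof.} By (\ref{sum}), the thread of $\gamma$ lies on at most $2de$ ramification divisors. Apply Proposition \ref{uniform} with $l=2de$. \hfill$\Box$

\begin{example}
Let $X$ be projective, with $\J(m)$ generated by global sections. The order of $\J$ on a branch of an integral curve of degree at most $s$, not contained in the singular locus, is at most $ms$. So a single $X_n$ is non-singular along the strict transforms of all these curves.
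\end{example}

\section{Approximation of valued points}

The equations of $X_n$ become more complicated as $n$ grows. Nevertheless, the precision with which a valued point must be known in order to find its center on $X_n$ does not depend on $n$.

\begin{proposition}\label{approx}
Let $L$ be complete of rank one, let $X$ be as in Notation \ref{minor}, and let $\gamma$ be a valued point with $\delta=\gamma(\Delta)\neq0$.
\begin{enumerate}
\item[{\rm i.}] For every $\zeta\in V^d$ with entries in $\m$ there is a valued point $\gamma^\zeta$, with the same thread as $\gamma$, such that $\gamma^\zeta(x)=\gamma(x)+\delta^2\zeta$ and $\gamma^\zeta(\Delta)\neq0$.
\item[{\rm ii.}] Every $k$-morphism $\gamma'\colon\Spec V\to X$ congruent to $\gamma$ modulo $\delta^2\m$ is a valued point with the same thread as $\gamma$.
\end{enumerate}
\end{proposition}

\noindent\textit{Proof.} i. The flow $\varphi=\sum_\alpha\varphi_\alpha z^\alpha$ of Lemma \ref{newton} preserves the ring $R_\infty$ of the thread of $\gamma$. For $f\in R_\infty$ put
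\[ \gamma^\zeta(f)=\sum_\alpha\gamma(\varphi_\alpha(f))\,\zeta^\alpha. \]
The series converges in $V$. It defines a homomorphism $R_\infty\to V$ congruent to $\gamma$ modulo $\m$, and therefore local. By (\ref{flow}),
\[ \gamma^\zeta(x)=\gamma(x)+\delta^2\zeta,\qquad\gamma^\zeta(y)=\gamma(y)+\delta v, \]
where $v$ has its entries in $\m$ and satisfies $v=H^\gamma(\zeta,v)$. Here $H^\gamma$ is obtained by applying $\gamma$ to the coefficients of $H$. In particular $\gamma^\zeta(\Delta)\equiv\delta$ modulo $\delta\m$, so $\gamma^\zeta(\Delta)\neq0$ and $\gamma^\zeta$ defines a valued point of $X$. Its restrictions to the $R_n$ are liftings to the $X_n$ with centers $\xi_n$. Liftings are unique, so the thread is the same.

ii. Write $\gamma'(x)=\gamma(x)+\delta^2\zeta$ and $\gamma'(y)=\gamma(y)+\delta v'$, where $\zeta$ and $v'$ have entries in $\m$. Since $F$ vanishes at $\gamma'$ and $\delta\neq0$, formula (\ref{fix}) gives $v'=H^\gamma(\zeta,v')$. The entries of $H$ lie in $(z)+(u)^2$, so the entries of $v-v'=H^\gamma(\zeta,v)-H^\gamma(\zeta,v')$ generate an ideal $I$ with $I\subset\m I$. Hence $v=v'$ and $\gamma'=\gamma^\zeta$. \hfill$\Box$

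\begin{theorem}\label{complete}
If an algebraically closed valued field $L$ of rank one has property {\rm(U)}, so does its completion $\hat L$.
\end{theorem}

\noindent\textit{Proof.} Let $\gamma$ have values in $\hat L$. We may assume that $X$ is affine, and choose $\Delta$ with $\delta=\gamma(\Delta)\neq0$. By density there is a $\zeta$ as in Proposition \ref{approx} with $\gamma(x)+\delta^2\zeta\in L^d$. Then $\gamma^\zeta(y)$ is a solution with non-zero jacobian determinant of the system $F(\gamma^\zeta(x),Y)=0$, whose coefficients are in $L$. Its entries are therefore algebraic over $L$, and belong to $L$. So $\gamma^\zeta$ is uniformized, and it has the same thread as $\gamma$. \hfill$\Box$

\begin{example}
By Theorems \ref{discrete} and \ref{complete}, the completed algebraic closure of $k'((t))$ has property (U), for any extension $k'$ of $k$. This field contains all the series $\sum c_it^{a_i}$ with $c_i\in k'$ and rational exponents $a_i\to\infty$. The denominators may be unbounded and divisible by $p$. The resulting valuations of $K$ need not have a finitely generated value group.
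\end{example}

\section{Abhyankar valuations and the space of orders}

Let $k'$ be an extension of $k$ and let $t=(t_1,\dots,t_r)$ be indeterminates. A total order on the group $\Z^r$ defines a monomial valuation of $k'(t)$, trivial on $k'$. A vector $w\in\R^r$ with $\Q$-linearly independent coordinates defines such an order, and we denote the corresponding valued field of rank one by $k'(t)_w$. An ordered basis $(\nu_1,\dots,\nu_r)$ of the dual lattice defines a lexicographic order, called \emph{rational} in \cite{GT}. As in \cite{EI} and \cite{GT}, the set of orders has the Hausdorff topology generated by the conditions $m>0$, for $m\in\Z^r$.

\begin{lemma}\label{rare}
Fix a finite extension $L$ of $k'(t)$ and a $k$-morphism $\eta$ from $\Spec L$ to the non-singular locus of $X$. Call $w$ \emph{bad} if, for some valuation of $L$ extending that of $k'(t)_w$, the morphism $\eta$ extends to a valued point which is not uniformized. The bad vectors are nowhere dense in $\R^r$.
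\end{lemma}

\noindent\textit{Proof.} Let $\mathcal Z$ be the set of valuation rings $V$ of $L$ which contain $k'$ and in which no monomial $t^m$ with $m\ne0$ is a unit. It is closed in $\{0,1\}^L$, hence compact. Each $V\in\mathcal Z$ defines an order on $\Z^r$, which depends continuously on $V$, and $V$ induces on $k'(t)$ the monomial valuation of this order.

Let $\mathcal Z_n$ consist of the $V\in\mathcal Z$ such that the lifting of $\eta$ to $X_n$ extends to $\Spec V$ with a singular center. On each chart of a finite affine covering of $X_n$, this asks that finitely many given elements of $L$ lie in $V$ and finitely many others in its maximal ideal. So $\mathcal Z_n$ is closed. The image $\mathcal B$ of $\bigcap_n\mathcal Z_n$ in the space of orders is then closed. By Theorem \ref{discrete} it contains no rational order.

Let $O\subset\R^r$ be open and non-empty. Choose a basis $(\nu_1,\dots,\nu_r)$ of $\Z^r$ and $\lambda>0$ with $\lambda\nu_1\in O$. There are finitely many $m_j\in\Z^r$, positive for the rational order of this basis, such that no order in $\mathcal B$ makes all of them positive. The open set
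\[ \{w\in O\mid\langle w,m_j\rangle>0\text{ for all }j\} \]
contains no bad vector. It is not empty, since it contains $\lambda(\nu_1+\epsilon\nu_2+\dots+\epsilon^{r-1}\nu_r)$ for small $\epsilon>0$. \hfill$\Box$

\begin{proposition}\label{generic}
There is a set $G_r\subset\R^r$ of vectors with $\Q$-linearly independent coordinates, depending only on $r$ and with meager complement, with the following property. For all $k$, $k'$ and $w\in G_r$, every valued field algebraic over $k'(t)_w$ has property {\rm(U)}.
\end{proposition}

\noindent\textit{Proof.} Consider the data $(k,k',L,X,\eta)$ of Lemma \ref{rare} for which $k$ is the perfect closure of a finitely generated field and $k'$ is finitely generated over $k$. Up to isomorphism there are countably many. Let $G_r$ be the complement of the rational hyperplanes and of all the corresponding sets of bad vectors, for both Semple-Nash sequences when $p=0$.

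Now let $k$ and $k'$ be arbitrary, let $w\in G_r$, and let $\gamma$ be a valued point of $X$ with values in an algebraic extension of $k'(t)_w$. We have $X=Y\otimes_{k_0}k$ for a variety $Y$ over the perfect closure $k_0$ of a finitely generated subfield of $k$. The extension $k/k_0$ is separable, so this base change commutes with the Semple-Nash modification, with normalization and with the formation of the singular locus. It is thus enough to uniformize the induced valued point of $Y$. That point has values in a finite extension of $k_0'(t)_w$, for some subfield $k_0'$ of $k'$ finitely generated over $k_0$. It is uniformized by the definition of $G_r$. \hfill$\Box$

\medskip
We can now state the main result on local uniformization.

\begin{theorem}\label{main}
Let $X$ be a variety over a perfect field $k$, and let $\nu$ be a valuation of its function field, trivial on $k$ and having a center on $X$. Assume that each constituent of $\nu$ embeds, as a valued field over $k$, in the completed algebraic closure of one of the following:
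\begin{enumerate}
\item[{\rm i.}] a valued field with value group $\Z$;
\item[{\rm ii.}] a field $k'(t_1,\dots,t_r)_w$ with $w\in G_r$.
\end{enumerate}
Then the center of $\nu$ on $X_n$ is non-singular for all large $n$.
\end{theorem}

\noindent\textit{Proof.} The algebraic closures have property (U) by Theorem \ref{discrete} and Proposition \ref{generic}. So do their completions, by Theorem \ref{complete}, and hence the constituents of $\nu$. We conclude by Lemma \ref{compose}. \hfill$\Box$

\medskip
Case ii.\ includes every Abhyankar valuation of rank one whose value group has a basis $w\in G_r$. Indeed, choose $t_i\in K$ of value $w_i$, and let $k'$ be generated by lifts of a transcendence basis of the residue field. Then $K$ is a finite extension of $k'(t)_w$.

\begin{example}
A condition on $w$ is necessary. In characteristic zero, \cite{CDLL} gives a pointed semigroup $S\subset\Z^4$ defining a singular normal toric variety, such that one chart of its Semple-Nash modification has semigroup $US\supset S$, where
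\[ U=\begin{pmatrix}-1&0&-2&1\\0&-1&-3&0\\1&0&2&0\\0&1&2&0\end{pmatrix}. \]
The inverse transpose of $U$ maps the dual cone of $S$ into itself, so by Brouwer's theorem it has an eigenvector $w$ in that cone. The characteristic polynomial $T^4-T^2-2T+1$ of $U$ is irreducible over $\Q$, so the coordinates of $w$ are $\Q$-linearly independent. Thus $w$ is positive on the non-zero elements of all the $U^nS$, and its monomial valuation has a singular center on every $X_n$.
\end{example}

\section{Interpretation of the main result as a canonical smooth model}

Let $X_n^o$ be the non-singular locus of $X_n$. Since $X_{n+1}\to X_n$ is an isomorphism over $X_n^o$, we have open immersions $X_n^o\subset X_{n+1}^o$. Let $X^\natural$ be the union of these schemes and $\pi\colon X^\natural\to X$ the natural map.

\begin{theorem}\label{model}
Let $X$ be a variety over a perfect field $k$.
\begin{enumerate}
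\item[{\rm i.}] The scheme $X^\natural$ is integral, separated and smooth over $k$. The map $\pi$ is surjective, and is an isomorphism over the non-singular locus of $X$.
\item[{\rm ii.}] If $Y\to X$ is a smooth morphism of varieties, then $Y^\natural=Y\times_XX^\natural$.
\item[{\rm iii.}] The map $\pi$ satisfies the valuative criterion of properness for every valued field with property {\rm(U)}, and in particular for every discrete valuation ring.
\item[{\rm iv.}] The scheme $X^\natural$ is quasi-compact if and only if some $X_n$ is non-singular.
\end{enumerate}
\end{theorem}

\noindent\textit{Proof.} The assertions in i.\ other than surjectivity hold for each $X_n^o$, and pass to the increasing union.

For iii., consider compatible maps $\Spec L\to X^\natural$ and $\Spec V\to X$. The first has its image in some $X_m^o$, and extends to a valued point of $X_m$ because $X_m\to X$ is proper. By property (U), the lifting of this point to some $X_n$ has its image in $X_n^o$. The extension is unique because $\pi$ is separated. Every point of $X$ other than the generic one is the center of a divisorial valuation, so $\pi$ is surjective.

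For ii., the sheaf $N_Y$ is the pull-back of $N_X$ tensored with the invertible sheaf $\det\Omega^1_{Y/X}$. Blowing-up, normalization and the non-singular locus all commute with smooth base change.

For iv., if $X_n$ is non-singular then $X^\natural=X_n$. Conversely, if $X^\natural$ is quasi-compact then $X^\natural=X_n^o$ for some $n$. By iii., every divisorial valuation with a center on $X_n$ has this center in $X_n^o$. Hence $X_n=X_n^o$. \hfill$\Box$

\begin{remark}
The valuations having a center on $X^\natural$ form an open subset of the Zariski-Riemann space of $X$. Theorem \ref{main} restricts its complement but does not determine it, and two questions remain open. We do not know whether $G_r$ can be taken of full Lebesgue measure. Nor do we know whether every valuation with value group contained in $\Q$ is uniformized. For a generalized power series with bounded exponents, the approximation by algebraic points used in Theorem \ref{complete} may be unavailable.
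\end{remark}

\end{document}
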